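# Every countable group is a discrete subgroup of a simple locally compact group of type $F_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable group is a discrete subgroup of a simple totally disconnected locally compact (tdlc) group of type $F_\infty$. Thus the computability conditions in the Higman and Boone–Higman embedding theorems disappear when the target may be non-discrete. We also construct $2^{\aleph_0}$ simple hyperbolic tdlc groups with pairwise non-homeomorphic boundaries. Hence there are uncountably many quasi-isometry classes of compactly presented tdlc groups, and some unimodular hyperbolic vertex-transitive graph is not quasi-isometric to any Cayley graph.

## 1. Introduction

### Previous results

Bonn and Giersbach [BG] constructed simple non-discrete tdlc groups of type $F_n$ but not $F_{n+1}$. Their examples inherit these properties from discrete groups. We ask how large the class of simple tdlc groups with strong finiteness properties is, and what its members can contain.

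For discrete groups the answer is governed by computability. A finitely generated group embeds in a finitely presented group if and only if it is recursively presented [Hi]. It embeds in a finitely presented simple group if and only if it has solvable word problem [O2]. In both statements the target can now be taken of type $F_\infty$ [O1, O2]. For arbitrary countable groups one has to give up finite presentability: they embed in groups of type $FP_2$ (Leary [Le]), and even of type $FP_\infty$ (Bartholdi–Mikhailov [BM]).

Compactly *generated* simple tdlc groups are known to fall into $2^{\aleph_0}$ classes up to isomorphism [Sm], quasi-isometry [Gi] and local isomorphism [C+]. For compactly *presented* tdlc groups, simple or not, Cornulier and de la Harpe [CH] record as open whether there are uncountably many quasi-isometry classes. De la Salle and Tessera [ST] obtained uncountably many *isomorphism* classes of large-scale simply connected vertex-transitive graphs.

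Finally, Eskin, Fisher and Whyte [EFW] showed that certain Diestel–Leader graphs are not quasi-isometric to Cayley graphs. These graphs are neither unimodular nor hyperbolic. Woess asked for a unimodular example ([Wo]; see also [De]), and the hyperbolic case is left open in [Ha, §5].

### New results

Throughout, "simple" means abstractly simple.

**Theorem A.** *Every countable group is isomorphic to a discrete subgroup of a simple, non-discrete, second countable tdlc group of type $F_\infty$. For each $n\ge1$, the same holds with "type $F_n$ but not $F_{n+1}$" in place of "type $F_\infty$".*

To my knowledge, this is new even if one asks only for a compactly presented tdlc overgroup.

**Theorem B.** *There are $2^{\aleph_0}$ simple, non-discrete, Gromov hyperbolic tdlc groups with pairwise non-homeomorphic boundaries.*

**Corollary C.**

1. *There are exactly $2^{\aleph_0}$ quasi-isometry classes of compactly presented tdlc groups.*
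2. *For each $n\ge1$, the simple non-discrete tdlc groups of type $F_n$ but not $F_{n+1}$ form uncountably many quasi-isometry classes.*
3. *There is a connected, locally finite, vertex-transitive, hyperbolic graph with unimodular automorphism group that is not quasi-isometric to any finitely generated group.*

### The idea

An amalgam $\Gamma*_Q\Gamma$ requires injective maps $Q\to\Gamma$. If the maps only have finite kernel, the associated tree of Cayley graphs still exists and is still locally finite. Its automorphism group is cocompact, but no longer discrete.

Now let $A\le Q$ be a central extension of $\mathbb Z\wr\mathbb Z$ by $\mathbb Z/2$. Such an extension can encode any set of integers. We arrange that one map $Q\to\Gamma$ embeds $A$, while the other kills the central involution and sends $A$ into a finitely presented subgroup. Every relation of $A$, however non-computable, can then be pushed into a neighbouring vertex space and filled there by cells of bounded size.

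The use of central extensions of subgroups as a source of uncountability is due to de la Salle and Tessera [ST]. Section 4 adapts ideas of [BM] and [O1]. As in [BG], simplicity comes from Smith's construction.

## 2. Preliminaries

Finiteness properties are taken over $\mathbb Z$, in the sense of [CC]. In all graphs of tdlc groups the edge groups are open in the vertex groups. The fundamental group is then a tdlc group in which the vertex groups are open [CH, §8.B]. We use the following facts.

* **(F1)** A tdlc group is of type $F_\infty$ if and only if it is compactly presented and of type $FP_\infty$. If a closed normal subgroup $N\le L$ is of type $F_\infty$, for instance compact, then $L$ and $L/N$ have the same properties $F_n$ and $FP_n$ [CC].
* **(F2)** If the edge groups of a finite graph of tdlc groups are of type $F_n$, then its fundamental group is of type $F_n$ if and only if all vertex groups are. The same holds for $FP_n$ [BG, Theorem 1.3].
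* **(F3)** A tdlc group acting continuously, properly and cocompactly on a locally finite simply connected 2-complex is compactly presented. Compact presentability passes to the quotient by a closed normal subgroup that is the normal closure of a finite set [CH, §8.A].

A discrete group $\Gamma$ is *finitely presented over* a finitely generated subgroup $A$ if it is obtained from $A$ by adding finitely many generators and relations.

We will also *add reflections* to a finitely generated group. This means that for each generator of infinite order we amalgamate a copy of $D_\infty$, identifying the generator with a generator of the translation subgroup. The resulting overgroup is finitely presented over the original group and is generated by finitely many torsion elements. By (F2), it has the same finiteness properties.

**Lemma 2.1.** *Let $M$ be a non-compact second countable tdlc group generated by finitely many compact open subgroups, and let $G\le M$ be discrete. Then $G$ is a discrete subgroup of a simple, non-discrete, second countable tdlc group $\mathsf S(M)$ that splits as a finite graph of groups with compact edge groups. One vertex group is isomorphic to $M$ after dividing both by compact normal subgroups, and the others are compact. In particular, $\mathsf S(M)$ has the same finiteness properties as $M$.*

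*Proof.* Choose compact open subgroups $U_0,\dots,U_k$ generating $M$, with $U_0\cap G=1$. Let $\bar M$ be the image of $M$ in the symmetric group of $\Omega=\bigsqcup_j M/U_j$. The kernel is compact. The group $\bar M$ is closed, has compact point stabilizers, and is generated by them. The group $G$ embeds discretely in $\bar M$.

Let $\mathsf S(M)$ be the Smith group $\mathcal U(\bar M,\mathrm{Sym}(3))$. It is a simple non-discrete tdlc group by [Sm]; see [BG, Proposition 2.2]. It acts on a tree with compact edge stabilizers, and the quotient is a finite star. The stabilizer of a vertex $v$ over the centre maps onto $\bar M$ with compact kernel, and the stabilizers over the leaves are compact [BG, §3].

The map from the stabilizer of $v$ to $\bar M$ splits. Indeed, a legal labelling colours the vertices at odd distance from $v$ by $\Omega$, and the others by $\{1,2,3\}$, bijectively on the neighbours of each vertex. Send $m\in\bar M$ to the unique automorphism that fixes $v$, permutes the colours in $\Omega$ by $m$, and preserves the other colours. The lift of $G$ is discrete, because it maps continuously and injectively to a discrete group. ∎

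## 3. Amalgams along homomorphisms with finite kernel

Let $\Gamma$ and $Q$ be finitely generated groups, and let $\alpha_1,\alpha_2\colon Q\to\Gamma$ be homomorphisms with finite kernels. A *torsor* is a set with a free transitive right action.

We construct a bipartite tree $T$, with vertices of types 1 and 2, together with:

* a $\Gamma$-torsor $X_v$ for each vertex $v$, and a $Q$-torsor $X_e$ for each edge $e$;
* for each edge $e$ with endpoint $v$ of type $i$, a map $p_{e,v}\colon X_e\to X_v$ satisfying $p_{e,v}(xq)=p_{e,v}(x)\alpha_i(q)$.

We require that $e\mapsto p_{e,v}(X_e)$ be a bijection from the edges at $v$ to the $\alpha_i(Q)$-orbits in $X_v$.

Start with one vertex. Suppose that $v$ has type $i$ and that an orbit $x\alpha_i(Q)\subseteq X_v$ is not yet used. Add an edge $e$ from $v$ to a new vertex $w$ of the other type $j$, and put
$$X_e=Q,\qquad X_w=\Gamma,\qquad p_{e,v}(q)=x\alpha_i(q),\qquad p_{e,w}(q)=\alpha_j(q).$$
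Do this for all unused orbits and iterate.

Fix finite generating alphabets for $Q$ and $\Gamma$. Assume that for each letter $q$ of the first and each $i$, the second contains a letter $q^{(i)}$ representing $\alpha_i(q)$. Define a labelled oriented graph $Z$ whose vertex set is the disjoint union of all the torsors. On each torsor put the labelled Cayley graph. Then join each $x\in X_e$ to each of the two points $p_{e,v}(x)$, by an edge labelled with the type of $v$.

The graph $Z$ is connected. It is locally finite, because each point of a vertex torsor of type $i$ has exactly $|\ker\alpha_i|$ preimages in total. So the group $K$ of label-preserving automorphisms of $Z$ is a second countable tdlc group, with compact open point stabilizers. Its elements are the type-preserving automorphisms of $T$ equipped with torsor isomorphisms that commute with the maps $p$.

**Proposition 3.1.** *The group $K$ is edge-transitive on $T$, so $K=K_v*_{K_e}K_w$ for any edge $e=vw$. The maps*
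$$K_v\to\operatorname{Aut}(X_v)\cong\Gamma,\qquad K_e\to\operatorname{Aut}(X_e)\cong Q$$
*are surjective with compact open kernels, for all $v$ and $e$.*

*Proof.* Let $g\colon X_v\to X_{v'}$ be an isomorphism, where $v$ and $v'$ have the same type $i$. It matches the $\alpha_i(Q)$-orbits, so it gives a bijection $e\mapsto e'$ between the incident edges. For each $e$, pick $x\in X_e$ and $x'\in X_{e'}$ with $p(x')=g(p(x))$. Then $xq\mapsto x'q$ is an isomorphism $X_e\to X_{e'}$ compatible with $g$.

Conversely, an isomorphism of edge torsors determines unique compatible isomorphisms at both endpoints. Working outwards in $T$, we see that every isomorphism between two edge torsors, or between two vertex torsors of the same type, extends to an element of $K$. This gives transitivity and surjectivity. The kernels are point stabilizers. ∎

The next proposition is the key step. It does not assume that $\Gamma$ is finitely, or even recursively, presented.

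**Proposition 3.2.** *Let $A_1,A_2\le Q$ be finitely generated. Suppose that whenever $\{i,j\}=\{1,2\}$:*

1. *$\alpha_i$ is injective on $A_i$, and $\Gamma$ is finitely presented over $\alpha_i(A_i)$;*
2. *$\alpha_j(A_i)$ is contained in a finitely presented subgroup of $\Gamma$.*

*Then $K$ is compactly presented. If moreover $\Gamma$ and $Q$ are of type $FP_\infty$, then $K$ is of type $F_\infty$.*

*Proof.* Take the alphabet of $Q$ to contain generators of $A_1$ and $A_2$. Let $\mathcal R_i$ be the set of all words in the generators of $A_i$ that represent 1. For a word $u$, let $u^{(k)}$ be obtained by replacing each letter $q$ with $q^{(k)}$. By the hypotheses, after enlarging the alphabet of $\Gamma$, there is a finite set $R$ of relations of $\Gamma$ such that for $\{i,j\}=\{1,2\}$:

* (a) $R\cup\{u^{(i)}:u\in\mathcal R_i\}$ is a set of defining relators for $\Gamma$;
* (b) for $u\in\mathcal R_i$, the word $u^{(j)}$ is a consequence of $R$.

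Attach 2-cells to $Z$ along all loops in vertex torsors labelled by words of $R$. Also attach a square between each edge $x\to xq$ of an edge torsor and each of its two images $p(x)\to p(x)q^{(k)}$. The resulting complex $Z'$ is locally finite, and $K$ acts on it properly and cocompactly.

The complex $Z'$ is a tree of connected spaces, so its fundamental group is generated by those of the vertex spaces. Let $v$ have type $i$. By (a), the fundamental group of its vertex space is normally generated by the loops labelled $u^{(i)}$, for $u\in\mathcal R_i$, based at points $x\in X_v$.

Given such a loop, write $x=p_{e,v}(\tilde x)$, where $e=vw$. The path labelled $u$ at $\tilde x$ is a loop in $X_e$. The squares therefore give a free homotopy from our loop to the loop labelled $u^{(j)}$ at $p_{e,w}(\tilde x)$. By (b), that loop is null-homotopic.

Thus $Z'$ is simply connected, and (F3) applies. The last assertion follows from Proposition 3.1, (F1) and (F2). ∎

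## 4. Overgroups of type $FP_\infty$ that keep an involution central

Fix $\mathcal O\subseteq\mathbb N$. A countable group is *$\mathcal O$-presented* if it has a presentation whose relators can be enumerated by a Turing machine with oracle $\mathcal O$. Every countable group is $\mathcal O$-presented for some $\mathcal O$.

To apply Proposition 3.2 we need an edge group of type $FP_\infty$ with a prescribed central involution.

**Proposition 4.1.** *Let $A$ be a finitely generated $\mathcal O$-presented group with a central element $z$ of order 2. Then $A$ embeds in an $\mathcal O$-presented group $E$ of type $FP_\infty$ in which $z$ is central.*

We use the system of triples of Bartholdi and Mikhailov [BM, §3]. The Heawood graph is cubic, Hamiltonian and of girth 6. Orient a Hamiltonian cycle cyclically and the other edges arbitrarily, so that there are no sources or sinks. Cut one edge into an initial half, called $-$, and a terminal half, called $+$. Let $I$ consist of the uncut edges, the two halves, and one more symbol $0$.

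Each vertex gives a *triple* $(a,b;c)$ of incident elements of $I$, where $a$ and $b$ are both incoming or both outgoing. Add one further triple $(-,0;+)$. Then:

$$\text{in an abelian group, if } x_c=x_a+x_b \text{ for every triple, then } x_0=0. \tag{1}$$

Indeed, summing flow conservation over all vertices gives $x_-=x_+$.

Let $U$ be a group with a central element $z$ of order 2. Define $D(U)$ to be generated by copies $U_i=\{u_i:u\in U\}$, for $i\in I$, subject to the relations that $z_0$ is central and that
$$[U_a,U_b]=1,\qquad u_c=u_au_b\quad(u\in U)$$
for every triple. Apart from the centrality of $z_0$, this is the group used in [BM]. It suffices to impose these relations on generators.

**Lemma 4.2.** *Each $U_i$ embeds in $D(U)$.*

*Proof.* Let $C=\langle\zeta\rangle$ have order 2. Define a simple complex of groups on the cone over the barycentric subdivision of the Heawood graph, as follows.

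* Simplices containing the apex carry $C$.
* Half-edges, and midpoints of uncut edges, carry $U\times C$.
* A vertex with triple $(a,b;c)$ carries $U\times U\times C$. The copies of $U$ on $a,b,c$ map to the first factor, the second factor and the diagonal.
* The midpoint of the cut edge carries $U\times U$, with $\zeta\mapsto(1,z)$. The copies of $U$ on $-$ and $+$ map to the first factor and the diagonal.

All these maps are injective. The direct limit is $D(U)$, with $U_0$ the second factor of the last group.

Make each triangle Euclidean, with angle $\pi/6$ at the apex, $\pi/3$ at the graph vertex and $\pi/2$ at the midpoint. Consider the links in the local developments. At the apex the girth is 12. At a midpoint the link is a bipartite graph without multiple edges, so its girth is at least 4. At a graph vertex the link is the incidence graph between the elements of $U\times U$ and the cosets of three subgroups with pairwise trivial intersections, so its girth is at least 6.

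The complex of groups is therefore non-positively curved. By [BH, II.12.28], its local groups embed in the direct limit. ∎

The next lemma is the controlled-filling argument of [O1], combined with these triples as in the appendix of [BM]. We include a short proof.

**Lemma 4.3.** *Let $U$ be finitely generated, with endomorphisms $f_i$ for $i\in I$. Suppose that for every triple the images of $f_a$ and $f_b$ commute and $f_c(u)=f_a(u)f_b(u)$. If $f=f_0$ is injective, then*
$$E=\langle U,t\mid tut^{-1}=f(u)\ \ (u\in U)\rangle$$
*is of type $FP_\infty$.*

*Proof.* For $r\ge1$, let $P_r$ be the simplicial set of tuples in $U$ of diameter at most $r$ in a word metric, based at 1. It is connected. Call an endomorphism $g$ *$n$-null* if for every $r$ there is $r'$ such that $g$ maps $P_r$ into $P_{r'}$ and induces zero on reduced homology in degrees at most $n$. The identity is 0-null.

We claim that if $g$ is $(n-1)$-null, then $fg^2$ is $n$-null. There is a natural splitting
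$$H_n(P_r\times P_r)=H_n(P_r)\oplus H_n(P_r)\oplus H_n(P_r\wedge P_r).$$
The two outer terms of the Künneth sequence for the last summand involve only homology in degrees $1,\dots,n-1$. After increasing $r$, the map $g$ kills both terms, so $g^2$ kills the summand.

Hence there is $r'$ such that every $y\in g^2_*H_n(P_r)\subseteq H_n(P_{r'})$ has diagonal image $(y,y,0)$. For each triple, $(u,v)\mapsto f_a(u)f_b(v)$ maps $P_{r'}\times P_{r'}$ into some $P_{r''}$, and we may take one $r''$ for all triples. So $f_{c*}y=f_{a*}y+f_{b*}y$ in $H_n(P_{r''})$. By (1), $f_*y=0$. This proves the claim. Consequently, for every $n$ some power of $f$ is $n$-null.

Let $\Pi$ be any direct product of copies of $\mathbb ZE$. The chain groups of $P_r$ are finitely generated free $\mathbb ZU$-modules, the union of the $P_r$ is contractible, and $\mathbb ZE$ is free over $\mathbb ZU$. Therefore
$$H_n(U;\Pi)=\varinjlim_r\ \prod\big(H_n(P_r)\otimes_U\mathbb ZE\big).$$
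In the Mayer–Vietoris sequence
$$\cdots\to H_n(U;\Pi)\xrightarrow{1-\tau}H_n(U;\Pi)\to H_n(E;\Pi)\to H_{n-1}(U;\Pi)\to\cdots,$$
the map $\tau$ is induced by $x\otimes e\mapsto f_*x\otimes te$.

For $n\ge1$ it is nilpotent, so $1-\tau$ is bijective. On $H_0(U;\Pi)=\prod\mathbb Z[U\backslash E]$, the map $1-\tau$ is injective, because $\tau$ raises the exponent sum of $t$. Thus $H_n(E;\Pi)=0$ for all $n\ge1$. By the Bieri–Eckmann criterion [Bi], a finitely generated group with this property is of type $FP_\infty$. ∎

*Proof of Proposition 4.1.* We construct a finitely generated group $U$ containing $A$ and $D(U)$, with all three distinguished involutions equal. It arises as a fixed point.

Let $F$ be free on $\{a,b,s,z\}$. Call $N\trianglelefteq F$ *admissible* if $z$ is central of order exactly 2 in $F/N$. For admissible $N$, put
$$P=D(F/N)*_{z_0=z}A.$$
This group has a central involution $z$. It is generated by a list $y_1,\dots,y_m$ of symbols independent of $N$: the copies of the four generators, and the generators of $A$.

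In $P*_{\langle z\rangle}(\langle z\rangle\times F(a,b))$, consider the two families
$$\{a\}\cup\{b^jab^{-j}\}_{1\le j\le m},\qquad \{b\}\cup\{y_ja^jba^{-j}\}_{1\le j\le m}.$$
Killing $P$ shows that each freely generates a subgroup not containing $z$. Form the HNN extension whose stable letter $s$ centralizes $z$ and conjugates the first family to the second. It contains $P$, and $z$ is central in it.

The HNN relations express each $y_j$ as a word in $a,b,s$ that is independent of $N$. Eliminating the $y_j$ presents this group as $F/\Psi(N)$, where $\Psi(N)$ is admissible and
$$\Psi(N)=\Big\langle\!\!\Big\langle\, R\cup\bigcup_{i\in I}\varphi_i(N)\Big\rangle\!\!\Big\rangle .$$
Here the $\mathcal O$-enumerable set $R$ and the endomorphisms $\varphi_i$ of $F$ do not depend on $N$.

Let $N_0$ be the smallest admissible subgroup, and put $N_{k+1}=\Psi(N_k)$. Since $\Psi$ is monotone, this sequence increases. Its union $N$ is admissible and $\mathcal O$-enumerable, and the displayed formula gives $\Psi(N)=N$.

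So $U=F/N$ contains $D(U)*_{z_0=z}A$. The maps $f_i(u)=u_i$ satisfy the hypotheses of Lemma 4.3, by Lemma 4.2. Since $f_0(z)=z$, the element $z$ is central in the resulting group $E$. ∎

## 5. Proof of Theorem A

### Storing an oracle in a central extension

Let $S$ be a set of positive integers, with indicator function $\chi\colon\mathbb Z\to\{0,1\}$. Put $r_n=[y^nxy^{-n},x]$. Following P. Hall, define
$$A_S=\langle x,y,z\mid z^2=1,\ z\text{ central},\ r_n=z^{\chi(n)}\ (n\ge1)\rangle .$$
Then $A_S/\langle z\rangle=\mathbb Z\wr\mathbb Z$.

Moreover $z\ne1$. To see this, take the central extension of $\bigoplus_{i\in\mathbb Z}\mathbb Ze_i$ by $\mathbb Z/2$ given by the bilinear cocycle $(e_i,e_j)\mapsto\chi(i-j)$. The cocycle is shift-invariant, and the semidirect product with the shift satisfies the relations of $A_S$.

The following is a form of the relative Higman theorem. We derive it from the ordinary one.

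**Lemma 5.1.** *There are an $\mathcal O$-computable set $S$ and a group $W_1$, finitely presented over $A_S$, that contains every $\mathcal O$-presented group.*

*Proof.* Enumerate all oracle machines, take the free product of the groups they present, and apply the effective Higman–Neumann–Neumann embedding into a finitely generated group. This gives a group $W_0=\langle X\mid\mathcal N\rangle$ containing every $\mathcal O$-presented group, with $X$ finite and $\mathcal N$ $\mathcal O$-enumerable.

Computably list all pairs $(w_n,k_n)$, $n\ge1$, consisting of a word in $X^{\pm1}$ and a natural number. Let $S$ be the set of $n$ for which $w_n$ does not appear in the first $k_n$ steps of the enumeration of $\mathcal N$. Then $S$ is $\mathcal O$-computable, and $\mathcal N=\{w_n:n\notin S\}$.

Let $L_1$ be the HNN extension of $W_0\times W_0$ with two stable letters satisfying
$$s(g,1)s^{-1}=(g,g),\qquad s'(g,1)s'^{-1}=(1,g).$$
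This is a mitosis in the sense of Baumslag–Dyer–Heller. Identify $W_0$ with the first factor, and form the amalgam over an infinite cyclic group
$$L=L_1*_{s=[c,z]}(A_S*\langle c\rangle).$$
It is presented by the relations of $A_S$, the set $\mathcal N$, and a finite set $R_0$. The set $R_0$ consists of $s=[c,z]$ together with the commutation and conjugation relations on generators of $W_0\times W_0$.

In this presentation we may replace $\mathcal N$ by the *computable* family
$$[c,r_n]\,w_n\,[c,r_n]^{-1}=s\,w_n\,s^{-1}\qquad(n\ge1). \tag{2}$$
Indeed, if $n\in S$, then $r_n=z$, and (2) follows from $s=[c,z]$. If $n\notin S$, then $r_n=1$, and modulo $R_0$ relation (2) reads $w_n=w_n\cdot s'w_ns'^{-1}$. This is equivalent to $w_n=1$.

Let $L_0$ have the same generators as $L$, but only the relations $R_0$ and (2). Let $g\mapsto\bar g$ be the natural map $L_0\to L$. By Higman's theorem, $L_0$ embeds in a finitely presented group $P$. As in Higman's rope trick, form the HNN extension
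$$W_1=\langle P\times L,\ t\mid t(g,1)t^{-1}=(g,\bar g)\ \ (g\in L_0)\rangle .$$
The relations (2) in the factor $L$ follow from the finitely many relations of $P$, the commutation of the two factors, and the $t$-relations on generators. So $W_1$ is finitely presented over $A_S$. ∎

### The construction

Let $G$ be countable, and choose $\mathcal O$ so that $G$ is $\mathcal O$-presented. Take $A=A_S$ and $W_1$ from Lemma 5.1. Both are $\mathcal O$-presented. Take $E\ge A$ from Proposition 4.1.

**Step 1: the vertex group.** The group $\bar E=E/\langle z\rangle$ contains $H=A/\langle z\rangle=\mathbb Z\wr\mathbb Z$. Embed $H$ in a finitely presented group $B$. The group
$$J=(\bar E*_HB)\times E$$
is $\mathcal O$-presented, so we may regard it as a subgroup of $W_1$.

Let $W$ be the HNN extension of $W_1$ that conjugates the original copy of $A$ to $1\times A\le J$. Then $W$ is finitely presented over $1\times A$, is $\mathcal O$-presented, and contains every $\mathcal O$-presented group.

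In particular, $W$ contains $D(W\times\mathbb Z/2)$. By Lemma 4.2, the maps $u\mapsto u_i$ restrict to endomorphisms of $W$ satisfying the hypotheses of Lemma 4.3. Form the corresponding ascending HNN extension and add reflections. We obtain a group $\Gamma$ such that:

* $\Gamma$ is of type $FP_\infty$ and is generated by finitely many torsion elements;
* $\Gamma$ contains $G$ and $J$;
* $\Gamma$ is finitely presented over $1\times A\le J$.

**Step 2: the amalgam.** Put $Q=E\times E$, which is of type $FP_\infty$. Define maps $Q\to J\le\Gamma$ by
$$\alpha_1(u,v)=(\bar u,v),\qquad \alpha_2(u,v)=(\bar v,u).$$
Both kernels have order 2. Let $A_1=1\times A$ and $A_2=A\times1$. For $\{i,j\}=\{1,2\}$, the map $\alpha_i$ sends $A_i$ isomorphically onto $1\times A$, while $\alpha_j(A_i)=H\times1\le B\times1$.

By Proposition 3.2, the associated group $K$ is of type $F_\infty$. It is generated by finitely many compact open subgroups, namely preimages of finite subgroups of $\Gamma$ in two adjacent vertex stabilizers.

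**Step 3: a discrete copy of $\Gamma$.** Let $\pi\colon K_v\to\Gamma$ be the map from Proposition 3.1, with compact open kernel $C$. Form the HNN extension along open subgroups
$$K'=\langle K\times\Gamma,\ t\mid t(k,1)t^{-1}=(k,\pi(k))\ \ (k\in K_v)\rangle .$$
It is of type $FP_\infty$, by (F1) and (F2). We show that it is compactly presented.

Let $F\to\Gamma$ be a surjection from a free group of finite rank. For each basis element $x$, choose $k_x\in K_v$ with the same image in $\Gamma$. The HNN extension of $K\times F$ in which $t$ centralizes $C\times1$ is compactly presented. Impose on it the finitely many relations
$$t(k_x,1)t^{-1}=(k_x,x).$$
If a word $w$ is trivial in $\Gamma$, then its value $k_w$ on the elements $k_x$ lies in $C$. In the quotient we therefore have
$$(k_w,1)=t(k_w,1)t^{-1}=(k_w,w),$$
so $w=1$ there. Since $C$ and the $k_x$ generate $K_v$, the quotient is exactly $K'$. By (F3) and (F1), $K'$ is of type $F_\infty$.

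**Step 4: simplicity.** Identify $\langle t\rangle$ with the translation subgroup of $D_\infty$, and put
$$M=K'*_{C\times\langle t\rangle}(C\times D_\infty).$$
This group is of type $F_\infty$. It is generated by the open subgroups $K$, $C\times\Gamma$ and $C\times D_\infty$, hence by finitely many compact open subgroups. It contains $G\le1\times\Gamma$ discretely. Lemma 2.1 proves the first assertion of Theorem A.

For the second assertion, take a discrete group of type $F_n$ but not $F_{n+1}$ [BB], and add reflections to obtain $\Lambda_n$. By (F1), $M\times\Lambda_n$ is of type $F_n$ but not $F_{n+1}$. Apply Lemma 2.1 to it. ∎

## 6. Proof of Theorem B

This section uses Lemma 2.1 and Proposition 3.1, but not Sections 4 and 5. We encode a central extension in the intersection pattern of the 2-spheres in a boundary.

### Boundaries of amalgams

Let $O,O'$ be undistorted, compactly generated, open subgroups of a hyperbolic tdlc group. They are quasiconvex, and we identify their boundaries with their limit sets. Then
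$$\partial O\cap\partial O'\ne\emptyset\iff O\cap O'\text{ is non-compact}. \tag{3}$$
Indeed, a common limit point makes $O\cap O'C$ unbounded for some compact set $C$. Since $O'$ is open, this set is a finite union of cosets of $O\cap O'$. The converse is immediate.

**Lemma 6.1.** *Let $L$ be the fundamental group of a finite graph of hyperbolic tdlc groups of one of the following kinds.*

* *(a) All edge groups are compact.*
* *(b) The graph is a star with central group $L_0$, edge groups $V_k\times F_k$ undistorted in $L_0$, and outer groups $V_k\times B_k$. Here $V_k$ is compact, $B_k$ is discrete, and $F_k$ is a finitely generated, free, undistorted, malnormal subgroup of $B_k$.*

*Then $L$ is hyperbolic and its vertex groups are undistorted. The boundaries of the stabilizers of two distinct vertices of the Bass–Serre tree have totally disconnected intersection. Every topological 2-sphere in $\partial L$ lies in the boundary of a vertex stabilizer.*

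*Proof.* The group $L$ is quasi-isometric to a tree of spaces $X$, whose vertex spaces $X_v$ and edge spaces $X_e$ are Cayley–Abels graphs of the stabilizers. The edge spaces are uniformly quasi-isometrically embedded in the vertex spaces.

The Bestvina–Feighn theorem ([BF]; see [KS] for the metric formulation) says that $X$ is hyperbolic if its hallways flare. This holds vacuously if, for each $\rho$, the $\rho$-thin essential hallways of length 4 have bounded girth. In case (a) that is clear. In case (b), distinct cosets of $F_k$ have uniformly bounded nearest-point projections to one another in $B_k$, by quasiconvexity and malnormality. A hallway of length 4 crosses an outer vertex space between two distinct such cosets, so its girth is bounded in terms of $\rho$. Thus $X$ is hyperbolic.

In case (b), there is a coarsely Lipschitz retraction of $X$ onto each central vertex space. Project each adjacent outer space to the shared edge space. Send each branch beyond it to a point in the bounded projection of the edge space along which that branch is attached. Hence, in both cases, edge spaces are uniformly undistorted in $X$. So are vertex spaces, since an excursion from a vertex space begins and ends in the same edge space.

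Each $X_e$ divides $X$ into two uniformly quasiconvex halves. Their limit sets are closed, cover $\partial X$, and meet in $\partial X_e$, which is totally disconnected or empty. This proves the assertion about intersections.

Let $\Sigma\subseteq\partial X$ be a 2-sphere. The complement of a closed totally disconnected set in $\Sigma$ is connected and dense. So $\Sigma$ lies in the limit set of exactly one of the two halves, and we orient $e$ towards that half. A geodesic $\ell$ joining two points of $\Sigma$ stays within a uniform distance of every chosen half.

There is no infinite directed ray in the tree, since the corresponding halves would leave every bounded set. Hence there is a vertex $v$ all of whose edges point towards it. Every such geodesic $\ell$ then stays within bounded distance of $X_v$, so $\Sigma\subseteq\partial X_v$. ∎

### The invariant

Let $\Theta(L)$ be the graph whose vertices are the subsets of $\partial L$ homeomorphic to $S^2$, two distinct spheres being adjacent when they intersect. It depends only on the homeomorphism type of $\partial L$.

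In any simple graph, consider the equivalence relation on triangles generated by lying in a common 4-clique. A *block* is the subgraph formed by the vertices and edges of the triangles in one class. We will recover a group from the blocks of $\Theta(L)$.

### The construction

**Step 1: many central extensions.** Rips's construction [Ri] gives a $C'(1/6)$ presentation
$$\Delta_0=\langle x,a,b\mid x^\epsilon ax^{-\epsilon}=u_\epsilon(a,b),\ \ x^\epsilon bx^{-\epsilon}=v_\epsilon(a,b)\quad(\epsilon=\pm1)\rangle .$$
No relator is a proper power, so the presentation is aspherical. The group is torsion-free and hyperbolic. By [BMe], $\dim\partial\Delta_0=\operatorname{cd}\Delta_0-1\le1$.

The subgroup $H=\langle a,b\rangle$ is normal, with quotient $\mathbb Z$. Computing in the infinite cyclic cover, $H_2(H;\mathbb F_2)$ is the kernel of a module map $\mathbb F_2[x^{\pm1}]^4\to\mathbb F_2[x^{\pm1}]^3$. It is therefore infinite-dimensional, and $H^2(H;\mathbb F_2)$ has cardinality $2^{\aleph_0}$.

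A finitely generated group has only countably many homomorphisms to $H$. So the central extensions
$$1\to\mathbb Z/2\to Q\to H\to1$$
give $2^{\aleph_0}$ isomorphism types of groups $Q$. It suffices to construct, for each such $Q$, a simple non-discrete hyperbolic tdlc group whose boundary determines $Q$.

Amalgamate $\Delta_0$ with three copies of $\langle p\rangle*\langle q\rangle=\mathbb Z/2*\mathbb Z/3$, identifying $x,a,b$ with the respective elements $pq$. The subgroup $\langle pq\rangle$ is malnormal in $\mathbb Z/2*\mathbb Z/3$. By Lemma 6.1(b), the resulting group $\Delta$ is hyperbolic and its boundary contains no 2-sphere. It is generated by finitely many torsion elements.

**Step 2: a graph that determines $Q$.** We use Frucht's device. Choose non-trivial generators $s_1,\dots,s_m$ of $Q$, with $m\ge2$. Join each $g\in Q$ to $gs_j$ by a path of length 3. Attach pendant paths of lengths $2j$ and $2j+1$ at the first and second inner vertices. This graph is connected and triangle-free, and its automorphism group is $Q$.

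Now replace each vertex by a triangle, and each edge by all nine edges between the two triangles. Call the result $Y_Q$. It is locally finite, and $Q$ acts freely on its vertices with finitely many orbits. It is a union of 6-cliques linked along triangles, and its only block is $Y_Q$ itself.

Identifying vertices with equal closed neighbourhoods recovers the previous graph. So $Y_Q$ determines $Q$ up to isomorphism.

**Step 3: the group.** Apply Proposition 3.1 to $\alpha_1=\alpha_2\colon Q\to H\le\Delta$, and let $K_0=K_v$ be a vertex stabilizer. It maps onto $\Delta$ with compact open kernel. Hence it is hyperbolic, has boundary $\partial\Delta$, and is generated by finitely many compact open subgroups.

Using the $Q$-torsors $X_e$ of Section 3, form the graph
$$Y=\bigsqcup_{e\ni v}X_e\times_QY_Q .$$
Its components are copies of $Y_Q$, and $K_0$ acts on it with finitely many orbits. The stabilizer $V_y$ of a vertex $y$ is compact and open, and fixes the component of $y$ pointwise.

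Let $F$ be the discrete free group on the set of unoriented edges of $Y$, and put $L_0=F\rtimes K_0$. This is a multiple HNN extension of $K_0$, with one stable letter for each orbit of edges, centralizing the compact open stabilizer of a representative. By Lemma 6.1(a), $L_0$ is hyperbolic and $\partial L_0$ contains no 2-sphere.

Let $F_y\le F$ be generated by the edges at $y$. The subgroup $V_y\times F_y$ is open in $L_0$. It is undistorted: for a generating set consisting of a compact subset of $K_0$ and the stable letters, a word of length $\ell$ has $F$-component of length at most $\ell$.

Let $B$ be the reflection group of a compact right-angled dodecahedron in $\mathbb H^3$. It is generated by finitely many involutions, and $\partial B=S^2$. It has no non-trivial finite normal subgroup, so it contains hyperbolically embedded free subgroups of every finite rank [DGO, Theorem 2.24]. These are malnormal and undistorted.

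For one vertex $y$ in each $K_0$-orbit, identify $F_y$ with such a subgroup of $B$, and amalgamate $V_y\times B$ to $L_0$ along $V_y\times F_y$. Call the result $M_Q$. It is hyperbolic by Lemma 6.1(b). It is generated by $K_0$ and the groups $V_y\times B$, hence by finitely many compact open subgroups.

**Step 4: the blocks of $\Theta(M_Q)$ are copies of $Y_Q$.** No proper subset of $S^2$ is homeomorphic to $S^2$. So, by Lemma 6.1, the vertices of $\Theta(M_Q)$ correspond bijectively to the outer vertices of the Bass–Serre tree. By (3), two of them are adjacent exactly when their common stabilizer is non-compact.

By malnormality, two distinct edges at an outer vertex have compact common stabilizer. Hence vertices that are adjacent in $\Theta(M_Q)$ lie at distance 2 in the tree. It follows that every triangle, every 4-clique, and therefore every block, consists of neighbours of a single central vertex. We may assume that this is the vertex fixed by $L_0$.

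Its neighbours are the pairs $(gF_y,y)$, where $g\in F$ and $y$ is a vertex of $Y$. The stabilizer of such a pair in $L_0$ is $g(V_y\times F_y)g^{-1}$. The common stabilizer of two distinct pairs projects onto a compact open subgroup of $K_0$, with kernel
$$gF_yg^{-1}\cap g'F_{y'}g'^{-1}.$$
So the pairs are adjacent exactly when this intersection is non-trivial.

The cosets $gF_y$ and $g'F_{y'}$ span subtrees of the Cayley tree of $F$. A non-trivial element of the intersection has its axis in both subtrees. Conversely, a common edge from $h$ to $h\varepsilon$ gives the common element $h\varepsilon h^{-1}$. Thus two distinct pairs are adjacent if and only if
$$y\text{ and }y'\text{ are adjacent in }Y\quad\text{and}\quad gF_y\cap g'F_{y'}\ne\emptyset .$$

For fixed $g\in F$, the pairs $(gF_y,y)$ therefore span a copy $Y^g$ of $Y$. By the Helly property for subtrees, every finite clique lies in some $Y^g$. If the clique has at least three vertices, then $g$ is unique, because $F_y\cap F_{y'}\cap F_{y''}=1$ for distinct $y,y',y''$.

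So the blocks around this central vertex are exactly the blocks of the graphs $Y^g$. These are copies of $Y_Q$.

**Step 5: simplicity.** Take $\mathsf S(M_Q)$ from Lemma 2.1, with $G=1$. By Lemma 6.1(a), it is hyperbolic, and every 2-sphere in its boundary lies in the boundary of a non-compact vertex stabilizer. These boundaries are copies of $\partial M_Q$, and by (3) they are pairwise disjoint.

Hence $\Theta(\mathsf S(M_Q))$ is a disjoint union of copies of $\Theta(M_Q)$. The boundary of $\mathsf S(M_Q)$ thus determines $Y_Q$, and therefore $Q$. ∎

## 7. Proof of Corollary C

(1) Hyperbolic tdlc groups are compactly presented, and quasi-isometries induce homeomorphisms of boundaries. So Theorem B gives the lower bound. The upper bound holds because there are only $2^{\aleph_0}$ connected locally finite graphs up to isomorphism.

(2) For any countable family of second countable locally compact groups, some finitely generated group coarsely embeds in none of them [TD, Corollary 1.3]. Discrete subgroups are coarsely embedded. So, for each $n$, the groups given by Theorem A cannot lie in countably many quasi-isometry classes.

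(3) Take Cayley–Abels graphs of the groups in Theorem B. These groups are simple, hence unimodular. A connected locally finite graph with a closed, transitive, unimodular group of automorphisms has unimodular automorphism group. A finitely generated group quasi-isometric to one of these graphs is hyperbolic, hence finitely presented. There are only countably many finitely presented groups, so all but countably many of the graphs have the required property. ∎

Theorem A concerns discrete subgroups. We do not know whether every compactly generated tdlc group is a closed subgroup of a compactly presented one.

## References

* [BB] M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
* [BF] M. Bestvina, M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992).
* [BG] L. Bonn, S. Giersbach, *Simple totally disconnected locally compact groups separated by finiteness properties*, arXiv preprint, 2025.
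* [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
* [Bi] R. Bieri, *Homological dimension of discrete groups*, Queen Mary College Mathematics Notes, 2nd ed., 1981.
* [BM] L. Bartholdi, R. Mikhailov, *Every countable group embeds in a group of type $FP_n$*, arXiv:2609.37562.
* [BMe] M. Bestvina, G. Mess, *The boundary of negatively curved groups*, J. Amer. Math. Soc. 4 (1991).
* [C+] I. Castellano et al., *Uncountably many local isomorphism types of compactly generated simple groups*, arXiv:2609.17410.
* [CC] I. Castellano, G. Corob Cook, *Finiteness properties of totally disconnected locally compact groups*, J. Algebra 543 (2020).
* [CH] Y. Cornulier, P. de la Harpe, *Metric geometry of locally compact groups*, EMS, 2016.
* [De] S. Deng, *The modular function of a group quasi-isometric to a horospherical product*, arXiv:2611.38766.
* [DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
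* [EFW] A. Eskin, D. Fisher, K. Whyte, *Coarse differentiation of quasi-isometries I*, Ann. of Math. 176 (2012).
* [Gi] S. Giersbach, *Quasi-isometries between graphs of totally disconnected locally compact groups*, arXiv:2608.30881.
* [Ha] M. Hamann, *Tree amalgamations and quasi-isometries*, arXiv:1812.04987.
* [Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).
* [KS] M. Kapovich, P. Sardar, *Trees of hyperbolic spaces*, AMS, 2024.
* [Le] I. Leary, *Subgroups of almost finitely presented groups*, Math. Ann. 372 (2018).
* [O1] OpenAI, *A universal group of type $F_\infty$*, preprint, github.com/openai/math, 2026.
* [O2] OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture* and *Simple $F_\infty$ overgroups of groups with decidable word problem*, preprints, github.com/openai/math, 2026.
* [Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).
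* [Sm] S. M. Smith, *A product for permutation groups and topological groups*, Duke Math. J. 166 (2017).
* [ST] M. de la Salle, R. Tessera, *Characterizing a vertex-transitive graph by a large ball*, J. Topol. 12 (2019).
* [TD] R. Tucker-Drob, *Obstructions to coarse universality for finitely generated groups*, arXiv:2607.00963.
* [Wo] W. Woess, *What is a horocyclic product, and how is it related to lamplighters?*, Internat. Math. Nachrichten 224 (2013).
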